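# The full metastable Γ-expansion and the Eyring–Kramers law without a Gibbs measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Di Gesù and Mariani expanded the low-temperature Fisher information by Γ-convergence. This functional is the Donsker–Varadhan functional of a gradient diffusion. We prove the full expansion on closed manifolds for an open and dense set of Axiom A drifts without cycles, and hence for an open and dense set of all drifts on an orientable surface. Nothing is assumed about the invariant measure, and the attractors may be limit cycles or strange attractors. For transitions from an equilibrium or limit cycle over a single saddle or saddle cycle, we also find the sharp rate. This proves the Bouchet–Reygner formula and extends it to quasi-potentials that are singular at the saddle.

## 1. Introduction and results

Let $M$ be a closed connected Riemannian manifold of dimension $d$, and let $b$ be a smooth vector field. Let $X$ be the diffusion with generator $L=\varepsilon\Delta+b\cdot\nabla$. Its Donsker–Varadhan functional is
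$$I_\varepsilon(\mu)=\sup_{u\in C^\infty,\ u>0}\ -\int \frac{Lu}{u}\,d\mu ,\qquad \mu\in\mathcal P(M).$$
If $b=-\nabla\Psi$ and $\varepsilon=1/\beta$, then $I_\varepsilon=\frac\beta2 I_\beta$, where $I_\beta$ is the Fisher information of [DM].

Following [LLM], a *full Γ-expansion* is a finite list of scales $\theta$, each negligible compared with the next, such that:

- $\theta I_\varepsilon$ Γ-converges at each scale, and Γ-converges to $0$ below the first scale;
- each limit is finite exactly on the zero set of the preceding limit;
- the last limit has a single zero.

### Previous results

The full expansion was proved in [DM] for gradients of Morse functions with distinct well depths. Landim, Lee and Mariani [LLM] allowed equal depths. Landim and Maura [LM] treated non-reversible diffusions on the circle.

Kim and Seo [KS] derive the expansion for non-reversible diffusions from an *assumed* metastable hierarchy. They verify the assumption for drifts with invariant measure $e^{-\Psi/\varepsilon}dx$. Both [LM] and [KS] single out the case of an unknown invariant measure as a central open problem. Generic vector fields were already proposed for study in [DM, §1.4].

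For general drifts, the Freidlin–Wentzell theory [FW] gives transition times only up to factors $e^{o(1)/\varepsilon}$. Sharp prefactors are known for Gibbs measures [BEGK, LS, BLM]. For non-Gibbsian drifts, Bouchet and Reygner [BR] derived a prefactor by formal WKB analysis. Le Peutrec, Michel and Nectoux [LMN] proved a formula for exit through a non-characteristic boundary, where no saddle is crossed.

### Setting

We assume throughout:

**(H)** The chain recurrent set of $b$ is hyperbolic. Equivalently, $b$ satisfies Axiom A and has no cycles.

This condition is $C^1$-open and holds for Morse–Smale fields. The chain recurrent set is then a finite disjoint union of transitive *basic sets*, which vary continuously with $b$. Among them are the attractors $A_0,\dots,A_n$, whose basins have dense union. Let $\mu_i$ be the SRB measure of $A_i$. For an equilibrium or closed orbit, this is its unique invariant probability.

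The *action* of a path is $\frac14\int|\dot\varphi-b(\varphi)|^2dt$. The quasi-potential $V(x,y)$ is the infimum of the action over paths from $x$ to $y$ of any duration. It is Lipschitz, satisfies the triangle inequality, and vanishes on $K\times K$ for every basic set $K$. Put $V_{ij}=V(A_i,A_j)$.

For $\emptyset\ne R\subset\{0,\dots,n\}$, an *$R$-forest* assigns one arrow $i\to j$ to each $i\notin R$, without cycles. Let $w(R)$ be the minimum of $\sum_{i\to j}V_{ij}$ over $R$-forests, and call the minimizing forests *optimal*. Our genericity condition is:

**(G)** For each $k$, the function $w$ has a unique minimizer $R_k$ among sets of cardinality $k+1$.

Let $\tau_R$ be the hitting time of a fixed compact neighbourhood of $\bigcup_{i\in R}A_i$ contained in the union of their basins. Define
$$J_{-1}(\mu)=\sup_{\psi\in C^\infty}-\int\big(|\nabla\psi|^2+b\cdot\nabla\psi\big)d\mu,\qquad
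J_0(\mu)=\begin{cases}\Lambda^+(\mu)-\operatorname{Ent}(\mu)&\mu\text{ invariant under }b,\\+\infty&\text{otherwise.}\end{cases}$$
Here $\Lambda^+$ is the integrated sum of the positive Lyapunov exponents, and $\operatorname{Ent}$ is the Kolmogorov–Sinai entropy.

### Results

**Theorem 1 (full expansion).**

(a) Assume (G). The attractors can be labelled so that $R_k=\{0,\dots,k\}$. The numbers $W_k=w(R_{k-1})-w(R_k)$ satisfy $W_1>\dots>W_n>0$. Let $\theta_k=E_x\tau_{R_{k-1}}$, for any fixed $x$ in the basin of $A_k$. Then $\varepsilon\log\theta_k\to W_k$, and
$$\varepsilon I_\varepsilon\xrightarrow{\Gamma}J_{-1},\qquad I_\varepsilon\xrightarrow{\Gamma}J_0,\qquad \theta_kI_\varepsilon\xrightarrow{\Gamma}J_k\quad(1\le k\le n).$$
Here $J_k(\mu)=\alpha_k$ if $\mu=\sum_{i\le k}\alpha_i\mu_i$, and $J_k=+\infty$ otherwise. This expansion, with scales $\varepsilon,1,\theta_n,\dots,\theta_1$, is full.

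(b) Among fields satisfying (H), condition (G) is $C^1$-open and $C^\infty$-dense. In particular, (a) holds for an open and dense set of all smooth vector fields on a closed orientable surface.

The next theorem needs no genericity. Given rates $r_{ij}$, put $F_R=\sum_{R\text{-forests}}\prod_{i\to j}r_{ij}$.

**Theorem 2 (sharp reduction).** There is a Markov generator $Q_\varepsilon$ on $\{0,\dots,n\}$, with rates $r_{ij}$, such that:

(a) $\varepsilon\log r_{ij}\to-V_{ij}$.

(b) Let $\liminf\varepsilon\log\theta>0$ and $\omega\in C^\infty(M)$. Then the principal eigenvalues of $\theta L+\omega$ and of $\theta Q_\varepsilon+\operatorname{diag}(\mu_i(\omega))$ differ by $o(1)$.

(c) Suppose also that $\theta^{-|R|}F_R/\sum_{R'}\theta^{-|R'|}F_{R'}\to\pi_R$ for all $R$, which always holds along a subsequence. Let $\lambda_\pi(\omega)$ be the largest real root of
$$P(z)=\sum_R\pi_R\prod_{i\in R}(z-\mu_i(\omega)).$$
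Then $\theta I_\varepsilon$ Γ-converges to $\mu\mapsto\sup_\omega\{\mu(\omega)-\lambda_\pi(\omega)\}$.

(d) Let $i\notin R$, and suppose $F_{R\cup\{j\}}=o(F_{R\cup\{i\}})$ for all other $j\notin R$. Then $E_x\tau_R\sim F_{R\cup\{i\}}/F_R$ for $x$ in the basin of $A_i$.

Thus $\theta_k\sim F_{R_k}/F_{R_{k-1}}$ under (G). The mean time from $A_i$ to the other attractors is always asymptotic to $1/\sum_{j\ne i}r_{ij}$.

We next compute the rates. Fix $i\ne j$ and put
$$U=V(A_i,\cdot),\qquad S=V(\cdot,A_j),\qquad \mathcal M=\{U+S=V_{ij}\},\qquad \mathcal M^\circ=\mathcal M\cap\{0<U<V_{ij}\}.$$
A *gate* is a basic set in $\mathcal M$ other than $A_i$ and $A_j$. Call $(i,j)$ **simple** if:

- $A_i$ and all gates are equilibria or closed orbits;
- $V(Z,A_j)=0$ for every gate $Z$;
- $V(Z,Z')>0$ for distinct gates $Z,Z'$.

In words, every optimal route climbs to one gate and then follows the flow.

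For a simple pair, we prove that $U$ is smooth near $A_i\cup\mathcal M^\circ$ and that $S$ is smooth near $\mathcal M^\circ$. We also prove that $\mathcal M^\circ$ is a union of orbits $\gamma$ of $b+2\nabla U$, the *instantons*, each running from $A_i$ to a gate.

Fix a small $s>0$, and let $d_i=\dim A_i\in\{0,1\}$. Let $C_->0$ be the smooth solution of
$$(b+2\nabla U)\cdot\nabla C_-+(\operatorname{div}b+\Delta U)C_-=0,\qquad \varepsilon^{(d_i-d)/2}\int_{U\le s}C_-e^{-U/\varepsilon}\to1. \tag{1}$$
For $x$ near $\mathcal M^\circ$, let $y_t$ be the orbit of $b-2\nabla S$ starting at $x$, and put
$$C_+(x)=\lim_{t\to\infty}(4\pi S(y_t))^{-1/2}\exp\Big(-\int_0^t\Delta S(y_u)\,du\Big). \tag{2}$$

**Theorem 3 (Eyring–Kramers law).** Let $(i,j)$ be simple. Let $\Sigma'$ be a small neighbourhood of $\Sigma\cap\mathcal M$ in $\Sigma=\{U=s\}$. Then $C_\pm$ are well defined and positive, and
$$r_{ij}\sim\varepsilon^{(d_i+1-d)/2}\int_{\Sigma'}C_-C_+\,|\nabla U|\,e^{-(U+S)/\varepsilon}. \tag{3}$$
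Write $\det^\perp$ for the determinant on $\dot\gamma^\perp$. If $\det^\perp\operatorname{Hess}(U+S)>0$ on every instanton, then there are finitely many instantons, and
$$r_{ij}\sim\varepsilon^{d_i/2}e^{-V_{ij}/\varepsilon}\sum_\gamma\kappa_\gamma,\qquad
\kappa_\gamma=\frac{(2\pi)^{(d-1)/2}\,C_-C_+\,|\dot\gamma|}{\sqrt{\det^\perp\operatorname{Hess}(U+S)}}. \tag{4}$$
The quantity $\kappa_\gamma$ is constant along $\gamma$.

No regularity of $U$ at the gate is assumed. With such regularity we recover the formula of [BR].

**Corollary 4.** Let $(i,j)$ be simple, with a single instanton $\gamma$, joining an equilibrium $a$ to an equilibrium $z$. Suppose $\operatorname{Hess}U(\gamma_t)$ has a nondegenerate limit $H_*$ as $t\to\infty$. Let $\lambda_+$ be the unstable eigenvalue of $Db(z)$. Then
$$r_{ij}\sim\frac{\lambda_+}{2\pi}\sqrt{\frac{\det\operatorname{Hess}U(a)}{|\det H_*|}}\ \exp\Big(-\int_{-\infty}^\infty(\operatorname{div}b+\Delta U)(\gamma_t)\,dt\Big)\,e^{-V_{ij}/\varepsilon}.$$

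Only arrows of optimal forests affect $F_R$ to leading order. The next statement therefore gives open sets of drifts on which Theorem 3 determines all the scales.

**Proposition 5.** Simplicity of a pair is a $C^1$-open condition. Suppose $-\nabla\Psi$ is Morse–Smale and $\Psi$ has distinct critical values. Then, for every $b$ in a $C^1$-neighbourhood of $-\nabla\Psi$, all arrows of all optimal forests are simple.

**Scope.** The limits $J_{-1}$ and $J_0$ are essentially known [KS, Ki]. The new results are those on the exponential scales, the genericity of the expansion, and the prefactors. We do not treat noncompact spaces or degenerate noise. For non-simple pairs, Theorems 1 and 2 hold, but we do not compute the prefactor of $r_{ij}$.

## 2. Tools and the first two scales

The constants $c,C>0$ are independent of $\varepsilon$. We use the Freidlin–Wentzell large deviation principle (LDP) on bounded time intervals, uniformly in the starting point.

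By (H), $V(A_i,y)>0$ for $y\notin A_i$, and $V(x,A_k)>0$ when $x$ lies in the basin of another attractor. Density of the basins gives $\min_jV(x,A_j)=0$ for all $x$. We also need three standard facts.

**(T1) Estimates at scale $\varepsilon$.** Let $v\ge0$ solve $\varepsilon\Delta v+\tilde b\cdot\nabla v+qv=0$ on $B(x,2\varepsilon)$, with $|\tilde b|+\varepsilon|q|\le C$. Then $\sup v\le C\inf v$ on $B(x,\varepsilon)$, and $\varepsilon|\nabla v(x)|\le Cv(x)$. These are the rescaled Harnack and gradient estimates.

**(T2) Barriers.** Let $Y$ have generator $\varepsilon\Delta+b_\varepsilon\cdot\nabla$ with $|b_\varepsilon|\le C$. Let $f$ be smooth, with $b_\varepsilon\cdot\nabla f\le-c$ on $\{t\le f\le t'\}$. Starting in $\{f\le t\}$, the probability of reaching $\{f=t'\}$ by a stopping time of mean at most $1/\varepsilon$ is at most $e^{-c'/\varepsilon}$. To see this, apply Dynkin's formula to $e^{\eta f/\varepsilon}$ with $\eta$ small.

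**(T3) Passages** [FW, Ch. 6]. Fix a small $\delta>0$. Taking successive last exits, any path from $x$ to $y$ contains consecutive, non-overlapping passages between the $\delta$-neighbourhoods of $x,K_1,\dots,K_m,y$. Here the $K_l$ are distinct basic sets, and each nontrivial passage avoids the open $\delta$-neighbourhoods of all basic sets. For every $B$ there is $T$ such that any path of duration $T$ avoiding these neighbourhoods has action at least $B$. The same $T$ works for all fields close to $b$.

Write $\lambda(\cdot)$ for the principal eigenvalue. The Donsker–Varadhan formula [DV] states that
$$\lambda(\theta L+\omega)=\max_\mu\{\mu(\omega)-\theta I_\varepsilon(\mu)\}.$$

**Lemma 6.** If $\lambda(\theta L+\omega)\to\lambda_0(\omega)$ for all smooth $\omega$, then $\theta I_\varepsilon$ Γ-converges to $\sup_\omega\{\mu(\omega)-\lambda_0(\omega)\}$.

*Proof.* On the compact metric space $\mathcal P(M)$, every sequence has a Γ-convergent subsequence. The limit is convex and lower semicontinuous. By convergence of minima its Legendre transform is $\lambda_0$, and this determines it. ∎

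**The scale $\varepsilon$.** Let $H(x,p)=|p|^2+b\cdot p$. Testing with $u=e^{\psi/\varepsilon}$ gives the Γ-liminf inequality for $\varepsilon I_\varepsilon$. Hence $\limsup\lambda(\varepsilon L+\omega)\le J_{-1}^*(\omega)$, where $*$ denotes the Legendre transform.

Conversely, write the principal eigenfunction as $e^{\phi_\varepsilon/\varepsilon}$, so that
$$\varepsilon\Delta\phi_\varepsilon+H(x,\nabla\phi_\varepsilon)+\omega=\lambda(\varepsilon L+\omega).$$
By (T1), $|\nabla\phi_\varepsilon|\le C$. Let $\lambda$ be a limit point of the eigenvalues. Weak convergence and convexity give a Lipschitz $\phi$ with $H(x,\nabla\phi)+\omega\le\lambda$ almost everywhere. For each $\eta>0$, mollification gives a smooth $\psi$ with $H(x,\nabla\psi)+\omega\le\lambda+\eta$. Thus $J^*_{-1}(\omega)\le\lambda$, and Lemma 6 gives $\varepsilon I_\varepsilon\xrightarrow{\Gamma}J_{-1}$.

Since $J_{-1}\le\|b\|_\infty^2/4$, all smaller scales have Γ-limit $0$. Rescaling $\psi$ shows that $J_{-1}(\mu)=0$ if and only if $\int b\cdot\nabla\psi\,d\mu=0$ for all $\psi$, that is, if and only if $\mu$ is invariant.

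**The scale $1$.** We quote two results valid under (H).

- Kifer [Ki]: $\lambda(L+\omega)$ converges to the pressure $\max\{\mu(\omega)+\operatorname{Ent}(\mu)-\Lambda^+(\mu):\mu\text{ invariant}\}$.
- Bowen–Ruelle [BoR]: $J_0$ is nonnegative, convex and lower semicontinuous, and its zero set is the convex hull of $\mu_0,\dots,\mu_n$.

Lemma 6 gives $I_\varepsilon\xrightarrow{\Gamma}J_0$. This settles the case $n=0$. From now on $n\ge1$.

## 3. Regeneration

We use the splitting idea of Nummelin [Nu], at spatial scale $\varepsilon$. Fix $a_i\in A_i$. Let $e_i(x,\cdot)$ be the exit distribution from $B(a_i,2\varepsilon)$, and put $\nu_i=e_i(a_i,\cdot)$. By (T1), $d\nu_i/de_i(x,\cdot)\le C$ for $x\in\bar B(a_i,\varepsilon)$.

When no trial is in progress and $X$ reaches a point $x\in\bar B(a_i,\varepsilon)$, a *trial* begins. It ends when $X$ leaves $B(a_i,2\varepsilon)$, say at $y$. Using an independent coin, declare it successful with probability
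$$\varepsilon^2\,\frac{d\nu_i}{de_i(x,\cdot)}(y)\le C\varepsilon^2.$$
Given the past at its start, the trial succeeds and ends in $dy$ with probability exactly $\varepsilon^2\nu_i(dy)$. By rescaling, its duration $D$ satisfies $c\varepsilon\le ED\le C\varepsilon$ and $Ee^{-D/\varepsilon}\le e^{-c}$.

Let $\sigma'$, $\sigma$ and $\iota$ be the start, the end and the index of the first successful trial. The mean number of trials up to $\sigma$ is $\varepsilon^{-2}$. Therefore
$$E\sigma\ge c/\varepsilon,\qquad E(\sigma-\sigma')\le C\varepsilon,\qquad \operatorname{Law}\big(X_\sigma\mid\iota,\ X|_{[0,\sigma']}\big)=\nu_\iota. \tag{5}$$
Write $P_i,E_i$ for the process started from $\nu_i$, and define
$$p_{ij}=P_i(\iota=j),\qquad r_{ij}=\frac{p_{ij}}{E_i\sigma}\ \ (j\ne i),\qquad h_j(x)=P_x(\iota=j),\qquad m_i(f)=\frac{E_i\int_0^\sigma f(X_t)dt}{E_i\sigma}.$$
The $r_{ij}$ are the rates of $Q_\varepsilon$.

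**Lemma 7.** For every $\eta>0$ and all small $\varepsilon$, we have $\sup_xP_x(\sigma>t)\le2\exp(-te^{-\eta/\varepsilon})$ for all $t$.

*Proof.* Fix a small $\delta$. By the LDP and $\min_jV(x,A_j)=0$, there is $T$ such that, from any point, $X_T$ is within $\delta$ of some $a_j$ with probability at least $e^{-\delta/\varepsilon}$. A trial in progress at that time ends within time $1$ with probability at least $1/2$.

Let $f=\exp(-N\operatorname{dist}(\cdot,a_j)/\varepsilon)$. For $N$ large, independently of $\delta$, we have $Lf\ge(N/\varepsilon)f$ on the annulus $\varepsilon\le\operatorname{dist}\le2\delta$. So $e^{-Nt/\varepsilon}f(X_t)$ is a submartingale there. Stopping at time $1$ shows that, from distance at most $\delta$, a new trial begins within time $1$ with probability at least
$$e^{-N\delta/\varepsilon}-e^{-2N\delta/\varepsilon}-e^{-N/\varepsilon}.$$
That trial succeeds within time $1$ with probability at least $\varepsilon^2/2$.

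Thus, whatever the past, a success occurs within time $T+3$ with probability at least $e^{-C\delta/\varepsilon}$. Take $\delta$ small and iterate. ∎

**Lemma 8.** For every $\eta>0$ there is $\delta>0$ such that, for small $\varepsilon$ and all $x,y$,
$$h_j(x)\le e^{-(V(x,A_j)-\eta)/\varepsilon},\qquad m_i(B(y,\delta))\le e^{-(V(A_i,y)-\eta)/\varepsilon}. \tag{6}$$
Moreover:

- $h_j\to1$ locally uniformly in the basin of $A_j$;
- $\varepsilon\log r_{ij}\to-V_{ij}$;
- $m_i\to\mu_i$ weakly.

*Proof.* Put $t_\varepsilon=e^{\delta/\varepsilon}$. By Lemma 7, the event $\{\sigma>t_\varepsilon\}$ contributes superexponentially little to both left sides in (6). So it suffices to bound the probability of visiting $B(y,\delta)$ from $x$ before time $t_\varepsilon$. The second bound loses only an extra factor $t_\varepsilon$.

Apply (T3) with $B>\max V+2$. The probability that some passage before $t_\varepsilon$ lasts longer than $T+1$ is at most $e^{-(B-1)/\varepsilon}$. Next apply the LDP on windows of length $T+2$. From any starting point, the probability of completing a shorter passage between the neighbourhoods of $K$ and $K'$ within time $t_\varepsilon$ is at most
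$$(t_\varepsilon+1)e^{-(V(K,K')-C\delta)/\varepsilon}.$$
By the strong Markov property, these bounds multiply along $x,K_1,\dots,K_m,y$. There are finitely many such sequences, so the triangle inequality gives the bound $e^{-(V(x,y)-C'\delta)/\varepsilon}$. A finite $\delta$-net makes it uniform in $x,y$. This proves (6), the assertion on $h_j$, and the upper bound on $r_{ij}$.

For the lower bound, the LDP gives $T$ such that $X_T$ is close to $a_j$ with $P_i$-probability at least $e^{-(V_{ij}+\eta)/\varepsilon}$. More than $\varepsilon^{-2}$ trials end before $T$ with probability at most $\exp(T/\varepsilon-c/\varepsilon^2)$. Otherwise, conditionally on the path, they all fail with probability at least $(1-C\varepsilon^2)^{\varepsilon^{-2}}\ge c$. After that, $\iota=j$ with probability tending to $1$. Since $\varepsilon\log E_i\sigma\to0$, the lower bound follows.

Finally, Dynkin's formula gives
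$$m_i(Lf)=\sum_{j\ne i}r_{ij}\big(\nu_j(f)-\nu_i(f)\big). \tag{7}$$
Let $e^f$ be the principal eigenfunction of $L+\omega$. Then $Lf+\omega\le\lambda(L+\omega)$, and $\operatorname{osc}f\le C/\varepsilon$ by (T1). So $m_i(Lf)\to0$, and every limit point $m$ of $m_i$ satisfies $m(\omega)\le J_0^*(\omega)$ for all $\omega$. Hence $J_0(m)=0$. By (6), $m$ is supported on $A_i$, so $m=\mu_i$. ∎

## 4. Proofs of Theorems 2 and 1

### Proof of Theorem 2

Part (a) is contained in Lemma 8.

**Parts (b) and (c).** Let $u>0$ solve $(\theta L+\omega)u=\lambda u$. Then $|\lambda|\le\|\omega\|_\infty$. Put
$$u_i=\nu_i(u),\qquad \xi=\theta^{-1}\int_0^\sigma(\omega(X_t)-\lambda)\,dt,\qquad \zeta=u(X_\sigma)/u_\iota .$$
By (T1), $\zeta\le C$. By (5), $\zeta$ has conditional mean $1$ given $\iota$ and the path up to $\sigma'$. Optional stopping, justified by Lemma 7, gives
$$u_i=\sum_j\tilde p_{ij}u_j,\qquad \tilde p_{ij}=E_i[e^\xi\zeta;\ \iota=j].$$

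On $\{\sigma\le\sqrt\theta\}$ we have $\xi=o(1)$ uniformly. The complement contributes superexponentially little, whereas $p_{ij}\ge e^{-C/\varepsilon}$. Hence $\tilde p_{ij}\sim p_{ij}$. Expanding $e^\xi$ and splitting the integral at $\sigma'$ also gives
$$\sum_j\tilde p_{ij}=1+\frac{E_i\sigma}{\theta}\big(m_i(\omega)-\lambda\big)+O(\varepsilon/\theta)+O\big(\theta^{-2}e^{o(1)/\varepsilon}\big).$$
Multiplying the equation for $u_i$ by $\theta/E_i\sigma$, we obtain the exact system
$$\theta\sum_{j\ne i}\tilde r_{ij}(u_j-u_i)+\tilde\omega_iu_i=\lambda u_i,\qquad \tilde r_{ij}\sim r_{ij},\quad\tilde\omega_i\to\mu_i(\omega).$$
Since all $u_i>0$, the number $\lambda$ is the Perron eigenvalue of $\theta\tilde Q+\operatorname{diag}\tilde\omega$.

By the matrix-forest theorem, the minor of $-\tilde Q$ with the rows and columns in $R$ deleted equals $\tilde F_R$. Hence
$$\det(z-\theta\tilde Q-\operatorname{diag}\tilde\omega)=\sum_{R\neq\emptyset}\theta^{\,n+1-|R|}\tilde F_R\prod_{i\in R}(z-\tilde\omega_i).$$
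Forest sums have positive terms, so $\tilde F_R\sim F_R$. Under the assumption of (c), the normalized polynomial therefore converges to the nonconstant polynomial $P$.

Every limit point of $\lambda$ is a real root of $P$. By Hurwitz's theorem, every root of $P$ is a limit of eigenvalues, and these have real part at most $\lambda$. Thus $\lambda\to\lambda_\pi(\omega)$, and Lemma 6 gives (c). The same argument applies to $\theta Q_\varepsilon+\operatorname{diag}(\mu_i(\omega))$. Passing to subsequences gives (b).

**Part (d).** Continue the trials forever, and let $\tau'$ be the end of the first success with index in $R$. Put $t_k=E_k\tau'$ for $k\notin R$, and $t_k=0$ for $k\in R$. For $k\notin R$ we have $t_k=E_k\sigma+\sum_jp_{kj}t_j$, that is, $(Q_\varepsilon t)_k=-1$.

So $t_k=\sum_{j\notin R}G(k,j)$, where $G$ is the Green function of the chain killed on $R$. The strong Markov property and Cramer's rule give
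$$G(k,j)\le G(j,j)=F_{R\cup\{j\}}/F_R.$$
Hence $t_i\sim\max_kt_k\sim G(i,i)$. This is exponentially large, being at least $1/\sum_jr_{ij}$.

Now $E_x\tau'=E_x\sigma+\sum_kh_k(x)t_k$. By Lemmas 7 and 8, this is asymptotic to $t_i$ in the basin of $A_i$. It is uniformly $o(t_i)$ on the neighbourhood defining $\tau_R$. Since $\tau_R\le\tau'$, the strong Markov property at $\tau_R$ gives (d). ∎

### Proof of Theorem 1(a)

We use an exchange argument for the convexity of Wentzell's forest minima (compare [FW, Ch. 6]). Take an optimal $R$-forest and an optimal $R'$-forest with $|R|>|R'|$. Some tree of the first, with root $r$, contains no point of $R'$. Exchange between the two forests the arrows leaving the vertices of this tree. No cycle is created, because no arrow of the first forest enters or leaves that tree. Thus
$$w(R)+w(R')\ge w(R\setminus\{r\})+w(R'\cup\{r\}).$$
For $(R,R')=(R_k,R_{k-1})$, condition (G) gives $R_k=R_{k-1}\cup\{r\}$. For $(R_{k+1},R_{k-1})$, the two new sets are distinct and have cardinality $k+1$, so $W_k>W_{k+1}$. Also $W_n=\min_{i\ne j}V_{ij}>0$.

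Theorem 2 gives $\varepsilon\log F_R\to-w(R)$ and $\theta_k\sim F_{R_k}/F_{R_{k-1}}$. The function $w(R)+|R|W_k$ is minimized exactly at $R_{k-1}$ and $R_k$. For $\theta=\theta_k$ we therefore have $\pi_{R_{k-1}}=\pi_{R_k}=\frac12$, and
$$P(z)=\tfrac12\big(z-\mu_k(\omega)+1\big)\prod_{i<k}\big(z-\mu_i(\omega)\big).$$
Its largest root is $\max\{\mu_0(\omega),\dots,\mu_{k-1}(\omega),\mu_k(\omega)-1\}=J_k^*(\omega)$. Thus $\theta_kI_\varepsilon\xrightarrow{\Gamma}J_k$. Fullness follows from the form of $J_k$ and the zero sets found in Section 2. ∎

### Proof of Theorem 1(b)

*Openness.* For basic sets $K,K'$, the number $V(K,K')$ is $C^1$-continuous in $b$. Upper semicontinuity follows by testing with a fixed path. For lower semicontinuity, apply (T3) to a nearly optimal path for a nearby field. Its passages have bounded number and duration, so their actions for the two fields differ by $o(1)$. Then let $\delta\to0$. Thus $w$ is continuous in $b$, and (G) is open.

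*Density.* First, every arrow $i\to j$ of an optimal forest satisfies
$$V_{ij}<V_{ik}+V_{kj}\qquad(k\ne i,j). \tag{8}$$
Suppose equality holds. If the forest path from $k$ avoids $i$, replace $i\to j$ by $i\to k$. Otherwise replace $i\to j$ and $k\to k'$ by $i\to k$ and $k\to j$. In both cases we get a strictly cheaper forest, a contradiction.

For smooth $f\ge0$, the field $(1+f)b$ has the same basic sets as $b$. Optimizing the time parametrization shows that its quasi-potential is
$$V^f=\inf\int(1+f)\,d\mathsf a,\qquad d\mathsf a=\tfrac12\big(|b||\dot\varphi|-b\cdot\dot\varphi\big)dt.$$
This formula makes sense for continuous $f\ge0$, and is locally Lipschitz in $f$ for the uniform norm.

Put $U_i=V(A_i,\cdot)$ and $f=\sum_i2^i\vartheta(U_i)$. Here $\vartheta\ge0$ is continuous, has integral $1$, and is supported in $(0,\eta)$ with $\eta$ small. Along every path, $d\mathsf a\ge dU_i$. Hence $V_{ij}^{tf}\ge V_{ij}+t2^i$ for $t>0$.

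Equality holds under (8). Indeed, nearly optimal paths avoid $\{U_k\le\eta\}$ for $k\ne i,j$. They can follow the flow at no cost once they enter $\{U_j\le\eta\}$. Along them, the total mass of $d\mathsf a-dU_i$ tends to $0$. Consequently
$$w^{tf}(R)=w(R)+t\sum_{i\notin R}2^i.$$
The sums on the right are distinct integers. Choose a smooth $\tilde f\ge0$ so close to $f$ that $|w^{t\tilde f}-w^{tf}|<t/3$ for $0<t\le1$. Then $(1+t\tilde f)b$ satisfies (G) for all small $t>0$.

The statement on surfaces follows from Peixoto's theorem [Pe] that Morse–Smale fields are open and dense there. ∎

## 5. Geometry of a simple transition

Fix a simple pair $(i,j)$. Motion along the flow inside an attractor is free, so $U$ and $-S$ are fixed points of the backward and forward Lax–Oleinik semigroups. We use the following standard consequences [Fa].

- $U$ and $S$ are semiconcave with linear modulus.
- From each $x$ there is a *calibrated* curve $\varphi:[0,\infty)\to M$, whose action on $[0,t]$ is $S(x)-S(\varphi_t)$. It is the projection of an orbit $(\varphi,p)$ of the Hamiltonian $H$ in $\{H=0\}$. If $S$ is differentiable at $x$, then $p_0=-\nabla S(x)$.
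- The same holds backward in time for $U$, with $p_0=\nabla U(x)$.

On these curves $\dot\varphi=b+2p$, the action is $\int|p|^2$, and $\big|\frac d{dt}|p|\big|\le C|p|$. So $p$ vanishes either identically or nowhere. For a forward curve, $\sup|p|^2\le CS(x)$ and $p\to0$. Its limit set is then connected and chain recurrent for $b$, so it lies in one basic set. The analogous statements hold backward.

Let $x\in\mathcal M^\circ$. The sum $U+S$ has a minimum at $x$, so both semiconcave functions are differentiable there, with $\nabla U=-\nabla S$. The two calibrated curves join into one Hamiltonian orbit $\gamma\subset\mathcal M$, along which $U$ is nondecreasing.

Since $U=V_{ij}$ on $A_j$ and on the gates, $\gamma$ comes from $A_i$. Its action is positive, so $p$ never vanishes and $S>0$ along $\gamma$. Since $S=0$ near $A_j$, the curve converges to a gate. These curves are the instantons.

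**Lemma 9.**

(a) Near $A_i$, the function $U$ is smooth, with positive definite Hessian transversally to $A_i$.

(b) Every gate has an unstable orbit in the basin of $A_j$.

(c) Let the gate $Z$ be the limit of an instanton. Near $Z$ there is a smooth function $\ell$ with $\nabla\ell\ne0$ and $\{\ell=0\}=W^s_{\rm loc}(Z)$, such that $\{\ell>0\}$ lies in the basin of $A_j$ and
$$b\cdot\nabla\ell=\ell|\nabla\ell|^2,\qquad S=\tfrac12\ell_-^2,\quad\text{where }\ell_-=\max(-\ell,0). \tag{9}$$

(d) $U$ and $S$ are smooth near $\mathcal M^\circ$.

*Proof.* Let $K$ be a hyperbolic equilibrium or closed orbit of $b$. Along $K\times\{0\}$, the linearized Hamiltonian flow is
$$\dot\xi=Db\,\xi+2\eta,\qquad\dot\eta=-Db^{\mathsf T}\eta,\qquad\text{so that}\quad \tfrac d{dt}\langle\xi,\eta\rangle=2|\eta|^2. \tag{10}$$
Thus $K\times\{0\}$ is hyperbolic, within $\{H=0\}$ in the case of a closed orbit. Its local unstable and stable manifolds $\mathcal L^u,\mathcal L^s$ are smooth and Lagrangian. By (10), their tangent vectors satisfy, respectively,
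$$\langle\xi,\eta\rangle(0)=2\int_{-\infty}^0|\eta|^2,\qquad\langle\xi,\eta\rangle(0)=-2\int_0^\infty|\eta|^2.$$
So neither has a vertical tangent vector. They are graphs of closed forms vanishing on $K$, hence graphs of $\nabla U^0$ and $-\nabla S^0$, with $U^0=S^0=0$ on $K$. The same identities show that the Hessians of $U^0$ and $S^0$ on $K$ are nonnegative, with kernels $TW^u(K)$ and $TW^s(K)$ respectively.

(a) A backward calibrated curve from $x$ near $A_i$ stays in $\{U\le U(x)\}$ and has small momentum. It therefore lies in $\mathcal L^u$. So $\nabla U=\nabla U^0$ almost everywhere, and $U=U^0$.

(b) Fix a small compact neighbourhood $\mathcal N$ of the gate $Z$. We use the following fact.

(∗) Suppose paths start at points tending to $Z$, have action tending to $0$, and first reach $\partial\mathcal N$ at points tending to $y$. Then $y\in W^u_{\rm loc}(Z)\setminus Z$.

Indeed, their durations tend to infinity, and a subsequence converges to a backward $b$-orbit of $y$ contained in $\mathcal N$.

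Let $\mathcal B=\{y\in W^u(Z)\setminus Z:S(y)=0\}$. This set is relatively closed. It is nonempty by (∗), since $V(Z,A_j)=0$.

For $y\in\mathcal B$, the calibrated curve is the $b$-orbit of $y$. It tends to a basic set $K$ with $V(Z,K)=S(K)=0$, so $K\subset\mathcal M$. We have $K\ne Z$ because $y$ is not chain recurrent. Simplicity then forces $K=A_j$. Hence $\mathcal B$ is exactly the part of $W^u(Z)\setminus Z$ in the basin of $A_j$. In particular it is also relatively open.

(c) Suppose $\mathcal B=W^u(Z)\setminus Z$. By (∗), every $b$-orbit starting near $Z$ would tend to $Z$ or to $A_j$. Then $S=0$ near $Z$, contradicting $S>0$ on the instanton.

So $W^u(Z)\setminus Z$ is disconnected. The unstable bundle is therefore an orientable line bundle, and $\mathcal B$ is one of the two branches. The hypersurface $W^s_{\rm loc}(Z)$ is two-sided.

Since $W^s_{\rm loc}(Z)\times\{0\}\subset\mathcal L^s$, the function $S^0$ vanishes with its gradient on this hypersurface. Its normal second derivative is positive. Hence $S^0=\ell^2/2$ for a smooth defining function $\ell$, which we choose positive on $\mathcal B$. The equation $H(x,-\nabla S^0)=0$ gives the first identity in (9).

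A $b$-orbit starting near $Z$ with $\ell>0$ leaves $\mathcal N$ with $\ell>0$. By (∗), it lies in the basin of $A_j$. Thus $S=0$ on $\{\ell\ge0\}$ near $Z$.

We claim that calibrated curves from points with $\ell<0$ close enough to $Z$ stay in $\mathcal N$. Otherwise, by (∗), their exit points accumulate on $\mathcal B$. Some exit point then has $S=0$ and $\ell>0$. This forces $p\equiv0$, which is impossible because $b$-orbits preserve the sign of $\ell$. So these curves lie in $\mathcal L^s$, and $S=S^0$ on $\{\ell<0\}$ near $Z$.

(d) This is a no-conjugate-point argument; compare [DD]. Let $x_0\in\mathcal M^\circ$, with instanton $\gamma_0=x_0$. For large $T$, the function $S$ is smooth near $\gamma_T$. Transport the graph of $-\nabla S$ there backward for time $T$ by the Hamiltonian flow. This gives a $d$-dimensional manifold $\mathcal L$ through $(x_0,-\nabla S(x_0))$.

The function $S$ is semiconcave, and it is touched from below at $x_0$ by the semiconvex function $V_{ij}-U$. In a chart, it therefore differs from its affine approximation at $x_0$ by $O(|x-x_0|^2)$. Applying the semiconcavity inequality at $x$, with increments of length $|x-x_0|$, gives
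$$|\nabla S(x)-\nabla S(x_0)|\le C|x-x_0| \tag{11}$$
at all nearby points of differentiability.

The calibrated curve from such a point is near $\gamma_T$ at time $T$. Hence $(x,-\nabla S(x))\in\mathcal L$. These points $x$ are dense, so (11) shows that the tangent space of $\mathcal L$ projects onto $T_{x_0}M$. Thus $\mathcal L$ is locally a smooth graph, which agrees with $-\nabla S$ almost everywhere. So $S$ is smooth near $x_0$. The proof for $U$ is the same, starting from (a). ∎

## 6. Proof of the Eyring–Kramers law

Write $h=h_j$ and $m=m_i$. We find sharp asymptotics for both and then compute a flux between them. The errors $e^{o(1)/\varepsilon}$ in (6) will be harmless, because they are only multiplied by probabilities $e^{-c/\varepsilon}$.

We use twice the following observation. Near a hyperbolic attracting equilibrium or closed orbit, the first derivative of the flow is bounded for $t\ge0$. By variation of constants, all higher derivatives grow at most polynomially.

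**Lemma 10.** Locally uniformly near $\mathcal M^\circ$, we have $h=\sqrt\varepsilon\,e^{-S/\varepsilon}(C_++o(1))$.

*Proof. Step 1: near the gate.* We use the error-function ansatz of [BEGK], with a corrected phase as in [BLM]. The field $b-2\ell\nabla\ell$ represents the flow on $\mathcal L^s$, so $Z$ is attracting for it. Along its orbits $y_t$, define
$$\ell_1(x)=\int_0^\infty\Delta\ell(y_t)\exp\Big(-\int_0^t|\nabla\ell|^2(y_u)\,du\Big)dt.$$
This function is smooth and solves $(b-2\ell\nabla\ell)\cdot\nabla\ell_1-|\nabla\ell|^2\ell_1=-\Delta\ell$. Therefore $\ell_\varepsilon=\ell+\varepsilon\ell_1$ satisfies
$$L\ell_\varepsilon=\ell_\varepsilon|\nabla\ell_\varepsilon|^2+O(\varepsilon^2).$$

Let $\Phi$ be the standard normal distribution function, and set
$$g=\Phi(\ell_\varepsilon/\sqrt\varepsilon),\qquad k_\varepsilon=\sqrt\varepsilon\,(\Phi'/\Phi)(\ell_\varepsilon/\sqrt\varepsilon)=\ell_-+O(\sqrt\varepsilon).$$
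Then $Lg/g=\varepsilon^{-1}k_\varepsilon\big(L\ell_\varepsilon-\ell_\varepsilon|\nabla\ell_\varepsilon|^2\big)=O(\varepsilon)$. Since $Lh=0$ away from the balls $\bar B(a_k,\varepsilon)$, the ratio $v=h/g$ solves
$$\tilde Lv+O(\varepsilon)v=0,\qquad\tilde L=\varepsilon\Delta+(b+2k_\varepsilon\nabla\ell_\varepsilon)\cdot\nabla.$$
By (6) and (9), $v\le e^{o(1)/\varepsilon}$.

Let $\Xi\ge0$ be a smooth strict Lyapunov function for $Z$ in $W^s_{\rm loc}(Z)$, extended by a smooth retraction. Consider the box $\{|\ell|\le\delta,\ \Xi\le\delta'\}$, with $\delta\ll\delta'\ll1$. Let $\tau$ be the exit time of the $\tilde L$-diffusion from it. Since $\inf_t\big(t+2\Phi'(t)/\Phi(t)\big)>0$,
$$\tilde L\ell_\varepsilon=(\ell_\varepsilon+2k_\varepsilon)|\nabla\ell_\varepsilon|^2+O(\varepsilon^2)\ge c\sqrt\varepsilon.$$
Thus $\sup_xE_x\tau\le C\varepsilon^{-1/2}$. By Khasminskii's lemma, the Feynman–Kac weight $e^{O(\varepsilon\tau)}$ tends to $1$ in $L^2$.

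In the box, the drift of $\tilde L$ increases $\ell$ on $\{\ell\le-\delta/2\}$ and decreases $\Xi$ on $\{\Xi\ge\delta'/2\}$, at rates bounded below. By (T2), starting from the half-size box, the exit is through $\{\ell=\delta\}$ except with probability $e^{-c/\varepsilon}$. That face is a compact subset of the basin of $A_j$, so $v\to1$ on it. The Feynman–Kac formula and Cauchy–Schwarz give $v\to1$ uniformly on the half-size box. Hence, locally uniformly in its part $\{\ell<0\}$,
$$\varepsilon^{-1/2}e^{S/\varepsilon}h\to(4\pi S)^{-1/2}e^{-\ell\ell_1}. \tag{12}$$

*Step 2: along the instanton.* Near $\mathcal M^\circ$, the function $\hat v=\varepsilon^{-1/2}e^{S/\varepsilon}h$ satisfies $\hat v\le e^{o(1)/\varepsilon}$ and
$$\varepsilon\Delta\hat v+(b-2\nabla S)\cdot\nabla\hat v-(\Delta S)\hat v=0.$$
For $x$ near a point of $\mathcal M^\circ$, the orbit $y_t$ of $b-2\nabla S$ stays in the smooth region and is in the region of (12) at some time $T$.

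Apply the Feynman–Kac formula up to time $T$, stopped if the diffusion deviates from $y_t$ by a small fixed distance. Such a deviation has probability at most $e^{-c/\varepsilon}$. Therefore, locally uniformly,
$$\hat v(x)\to\big[(4\pi S)^{-1/2}e^{-\ell\ell_1}\big](y_T)\ \exp\Big(-\int_0^T\Delta S(y_t)\,dt\Big).$$
This holds for all large $T$. Letting $T\to\infty$ identifies the limit with (2). ∎

Choose $s_0>0$ so small that $\bar\Omega$, where $\Omega=\{U<s_0\}$, lies in the basin of $A_i$ and in the region of Lemma 9(a). Require also $|\nabla U|^2\ge cU$ on $\bar\Omega$, and $3s_0<\min_{k\ne i}V_{ik}$.

**Lemma 11.** Locally uniformly in $\Omega\setminus A_i$, the density of $m$ is $\varepsilon^{(d_i-d)/2}e^{-U/\varepsilon}(C_-+o(1))$.

*Proof. Step 1: construction of $C_-$.* Put $b^*=-b-2\nabla U$ and $q=\operatorname{div}b+\Delta U$. Then $b^*\cdot\nabla U=-|\nabla U|^2\le-cU$.

By (10), $b^*$ and $b$ have the same Lyapunov exponents on $A_i$. Hence $q=\frac12(\operatorname{div}b-\operatorname{div}b^*)$ has zero mean on $A_i$. So there is a smooth $f_0$ such that $q_1=q-b^*\cdot\nabla f_0$ vanishes on $A_i$. With $\phi^*$ the flow of $b^*$, set
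$$\log C_-=f_0-\int_0^\infty q_1\circ\phi^*_t\,dt+\text{const}.$$
The integrand decays exponentially in $C^0$ and grows at most polynomially in every $C^k$. By interpolation, it decays exponentially in every $C^k$. So $C_-$ is smooth and solves (1), with the constant fixed by Laplace's method. The equation extends $C_-$ along the instantons.

*Step 2: removing the source.* Let $L^\dagger$ be the formal adjoint of $L$, and put $r_i=\sum_{k\ne i}r_{ik}$. By (7), $L^\dagger m=-r_i\nu_i$ near $\bar\Omega$.

Let $m'$ be $r_i$ times the expected occupation measure of $X$, started from $\nu_i$ and killed on $\partial\Omega$. By the LDP, the mean exit time from $\Omega$ is at most $e^{(s_0+o(1))/\varepsilon}$. So $m'$ has mass at most $e^{-2s_0/\varepsilon}$. By (T1), its density is $o(e^{-U/\varepsilon})$ locally in $\Omega\setminus A_i$.

The difference $\bar m=m-m'$ solves $L^\dagger\bar m=0$ in $\Omega$, and equals $m\ge0$ on $\partial\Omega$. It is therefore smooth. It is also nonnegative, by Green's formula against solutions of $L\psi\le0$ with $\psi|_{\partial\Omega}=0$. Write
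$$\bar m=\varepsilon^{(d_i-d)/2}C_-e^{-U/\varepsilon}v.$$
Since $\bar m\le m$, (6) and (T1) give $v\le e^{o(1)/\varepsilon}$ locally in $\Omega$. Moreover,
$$\varepsilon\Delta v+(b^*+2\varepsilon\nabla\log C_-)\cdot\nabla v+\varepsilon\,\frac{\Delta C_-}{C_-}\,v=0. \tag{13}$$
Fix $0<s<s'<s_0$, and let $v^*=\max_{\{U\le s\}}v$. Since $\bar m(U\le s)\to1$, the normalization in (1) gives $\liminf v^*\ge1$. For the same reason, it suffices to prove that $v/v^*\to1$ uniformly on $\{U\le s\}$.

*Step 3: $v$ is asymptotically constant.* Let $Y$ be the diffusion with the drift in (13), extended from $\{U\le s'\}$ to $M$ with uniform $C^1$ bounds. Start it in $\{U\le s\}$. By the LDP and (T2), except with probability $e^{-c/\varepsilon}$, it stays in $\{U<s'\}$ during $[0,1]$ and in $\{U\le s\}$ during $[1,\varepsilon^{-1/2}]$.

Put $f=1-v/v^*$ on $\{U\le s\}$ and $f=1$ elsewhere, so that $0\le f\le1$. The Feynman–Kac formula, stopped on $\{U=s'\}$, gives
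$$f(x)=E_xf(Y_\tau)+o(1), \tag{14}$$
uniformly over $x\in\{U\le s\}$ and stopping times $1\le\tau\le\varepsilon^{-1/2}$.

For each $\eta\in(0,1)$ there is $\rho$ such that $Y$ visits $O=\bar B(a_i,\rho\sqrt\varepsilon)$ during $[1,\varepsilon^{-1/2}]$ with probability at least $1-\eta$, uniformly in $x$. Indeed, the generator applied to $U$ is at most $-cU+C\varepsilon$. So at time $C\log(1/\varepsilon)$, the process is within $O(\sqrt\varepsilon)$ of $A_i$ in probability. If $A_i$ is a closed orbit, Gronwall's inequality shows that $Y$ follows it within $O(\sqrt\varepsilon)$ for one more period, and so passes near $a_i$.

Apply (14) at a maximum point of $v$, with $\tau$ the first visit to $O$ after time $1$, truncated at $\varepsilon^{-1/2}$. This gives $\min_Of=o(1)$.

We now use Wang's Harnack inequality [Wa]. For $\varepsilon\Delta$ plus a drift bounded in $C^1$, it gives
$$(P_1f(x))^2\le e^{C\operatorname{dist}(x,y)^2/\varepsilon}\,P_1(f^2)(y),$$
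where $P_1$ is the transition operator at time $1$. Together with (14) for $\tau=1$, this yields $\max_Of=o(1)$. A last application of (14), with the visit time, gives $f\le\eta+o(1)$ on $\{U\le s\}$. Since $\eta$ is arbitrary, the lemma follows. ∎

### Proof of Theorem 3

Let $\chi$ be a smooth function of $U$, equal to $0$ near $A_i$ and to $1$ outside a compact subset of $\Omega$. The bounded martingale $N_t=P_i(\iota=j\mid\mathcal F_t)$ equals $h(X_t)$ whenever $t<\sigma$ and no trial is in progress. In particular, it does so while $X_t$ is near $\operatorname{supp}\nabla\chi$.

We have $\chi(X_0)=0$ and $\chi(X_\sigma)N_\sigma=\mathbf 1_{\{\iota=j\}}$. Itô's product formula and an integration by parts give
$$r_{ij}=\int m\,(hL\chi+2\varepsilon\nabla\chi\cdot\nabla h)=\int\nabla\chi\cdot\mathcal J,\qquad\mathcal J=mhb+\varepsilon(m\nabla h-h\nabla m).$$
Away from the trial balls, $\operatorname{div}\mathcal J=mLh-hL^\dagger m=0$. So $r_{ij}$ is exactly the flux of $\mathcal J$ through $\Sigma$. This is an analogue of the interaction formula of Helffer and Sjöstrand [HS].

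By (T1) and (6), we have $|\mathcal J|\le Cmh\le e^{-(V_{ij}+c)/\varepsilon}$ on $\Sigma\setminus\Sigma'$.

Near $\Sigma'$, Lemmas 10 and 11 apply. The normalized amplitudes converge uniformly to continuous functions, so their oscillation on $\varepsilon$-balls tends to $0$. They solve equations with bounded drift and bounded potential. The rescaled interior gradient estimate therefore gives $\varepsilon\nabla\log h\to-\nabla S$ and $\varepsilon\nabla\log m\to-\nabla U$. Thus
$$\mathcal J=\varepsilon^{(d_i+1-d)/2}\,C_-C_+\,e^{-(U+S)/\varepsilon}\,(\mathbf u+o(1)),\qquad\mathbf u=b+\nabla U-\nabla S.$$
The weight concentrates on $\Sigma\cap\mathcal M$. There, the normal component of $\mathbf u=b+2\nabla U$ is $|\nabla U|$. This proves (3).

The Hamilton–Jacobi equations for $U$ and $S$ give $\mathbf u\cdot\nabla(U+S)=0$. By (2), $(b-2\nabla S)\cdot\nabla C_+=C_+\Delta S$. Together with (1), this gives $\operatorname{div}(C_-C_+\mathbf u)=0$ along each instanton.

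Consider the Poincaré map of $\mathbf u$ between two normal sections of $\gamma$. It preserves $U+S$, and its differential at $\gamma$ preserves the volume form weighted by $C_-C_+|\dot\gamma|$. Hence nondegeneracy and the value of $\kappa_\gamma$ do not depend on the point of $\gamma$.

Each instanton crosses $\Sigma$ once. In the nondegenerate case the crossings are isolated in a compact set, so there are finitely many. At a crossing, the Hessian of $(U+S)|_\Sigma$ has determinant
$$\frac{|\nabla U|^2}{|\dot\gamma|^2}\,{\det}^\perp\operatorname{Hess}(U+S).$$
Laplace's method now turns (3) into (4). ∎

### Proof of Corollary 4

Differentiating (9) at $z$ gives $|\nabla\ell(z)|^2=\lambda_+$. On $\gamma$ near $z$, we have $|\dot\gamma\cdot\nabla\ell|=|\ell||\nabla\ell|^2$.

The matrix $G=\operatorname{Hess}(U+S)$ annihilates $\dot\gamma$. Also $G-\nabla\ell\otimes\nabla\ell=\operatorname{Hess}U+\ell\operatorname{Hess}\ell\to H_*$. The rank-one determinant formula gives
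$${\det}^\perp G\cdot\frac{\ell^2|\nabla\ell|^4}{|\dot\gamma|^2}=\big|\det(G-\nabla\ell\otimes\nabla\ell)\big|\longrightarrow|\det H_*|>0.$$
So $\gamma$ is nondegenerate. Since $C_+\sim(2\pi)^{-1/2}|\ell|^{-1}$ along $\gamma$,
$$\kappa_\gamma=(2\pi)^{d/2-1}\lambda_+|\det H_*|^{-1/2}\lim_{t\to\infty}C_-(\gamma_t).$$
In particular this limit exists. Finally, (1) gives
$$C_-(\gamma_t)=(2\pi)^{-d/2}\sqrt{\det\operatorname{Hess}U(a)}\ \exp\Big(-\int_{-\infty}^t(\operatorname{div}b+\Delta U)(\gamma_u)\,du\Big).$$
Substituting into (4) proves the corollary. ∎

## 7. Proof of Proposition 5

By the continuity of $V(K,K')$ in $b$, the gates of a nearby field are continuations of gates of $b$, and the inequalities $V(Z,Z')>0$ persist. The equality $V(Z,A_j)=0$ persists by Lemma 9(b) and the continuity of local unstable manifolds. So simplicity is open.

Optimal forests of a nearby field are optimal for the original field. It therefore remains to treat $b=-\nabla\Psi$.

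Form a graph whose vertices are the minima. Each index-one critical point $z$ gives an edge of weight $\Psi(z)$, joining the limits of its two unstable orbits. These limits are minima by the Morse–Smale property.

Let $\Psi_{ij}$ be the mountain-pass height between $A_i$ and $A_j$. By Morse theory, $\Psi_{ij}\le t$ exactly when $i$ and $j$ are connected by edges of weight at most $t$. Since $\frac14|\dot\varphi+\nabla\Psi|^2=\frac14|\dot\varphi-\nabla\Psi|^2+\dot\varphi\cdot\nabla\Psi$, we have
$$V(x,y)-V(y,x)=\Psi(y)-\Psi(x),\qquad V_{ij}\ge\Psi_{ij}-\Psi(A_i). \tag{15}$$
We also have $V_{ij}\le\Psi(z)-\Psi(A_i)$ if the edge $z$ joins $i$ and $j$.

Let $N(t)$ be the number of components missing $R$ in the subgraph with all vertices and with the edges of weight at most $t$. Every $R$-forest has at least $N(t)$ arrows with $\Psi_{ij}>t$. Kruskal's minimal spanning forest rooted in $R$ has exactly $N(t)$ edges of weight greater than $t$. Integrating in $t$ and comparing with that forest shows that every arrow of an optimal forest satisfies $V_{ij}=\Psi_{ij}-\Psi(A_i)$.

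Fix such an arrow. Let $z$ be the unique critical point at height $\Psi_{ij}$, which has index one, and let $K\in\mathcal M$ be any critical point. Nearly optimal paths from $A_i$ to $A_j$ through $K$ stay below $\Psi_{ij}+o(1)$. By the deformation lemma they pass arbitrarily close to $z$.

If they do so before $K$, then $V(z,K)=0$. If they do so after $K$, then $V(K,z)=\Psi(z)-\Psi(K)$, and (15) again gives $V(z,K)=0$. Hence $K$ is $z$ or an endpoint of its edge. Taking $K=A_i$ and $K=A_j$ identifies the two endpoints. So $z$ is the only gate and $V(z,A_j)=0$, which means that the pair is simple. ∎
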